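# Indirect Inference for Volatility under General Microstructure Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately integrated volatility can be estimated from $n$ high-frequency prices contaminated by i.i.d. noise with a known, non-Gaussian density. The optimal rate $r$ solves $nr^2H^2(r)=1$, where $H(r)$ is the Hellinger distance between the noise and its translate by $r$. We also identify the exact local minimax constant. A local indirect inference estimator attains this constant, and it obeys a feasible central limit theorem under stochastic volatility with leverage and volatility jumps. For noise with finite Fisher information $I$, the optimal variance is $8(nI)^{-1/2}\int\sigma_t^3dt$, which is below the usual benchmark unless the noise is Gaussian. For the one-sided noise of limit order books, with boundary density $\lambda$, it is a universal multiple of $(n\lambda)^{-2/3}\int\sigma_t^{10/3}dt$.

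*JEL Classification:* C13, C14, C58

## 1 Introduction

Prices recorded at high frequency differ from the efficient price by microstructure noise, and recovering volatility from such data is a central problem of financial econometrics. The standard model is
$$Y_i=X_{i/n}+\varepsilon_i,\quad i=1,\dots,n,\qquad dX_t=\mu_t\,dt+\sigma_t\,dW_t. \tag{1}$$
Multi-scale estimators (Zhang, 2006), realized kernels (Barndorff-Nielsen et al., 2008) and pre-averaging (Jacod et al., 2009) all estimate $\int_0^1\sigma_t^2dt$ at the rate $n^{-1/4}$.

These methods are judged against a bound derived for Gaussian noise. If the noise has variance $\tau^2$, the bound is $8\tau n^{-1/2}\int\sigma_t^3dt$. It is due to Gloter and Jacod (2001) for parametric volatility and to Reiß (2011) for nonparametric volatility. Altmeyer and Bibinger (2015) attain it under stochastic volatility, and Jacod and Mykland (2015) come close with pre-averaging. Gaussian quasi-likelihood keeps its asymptotic variance when the noise is not Gaussian (Aït-Sahalia et al., 2005), but this does not say what the best possible variance then is.

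Even the rate can change. Best ask quotes lie above the efficient price, so their noise is one-sided. For this case Bibinger et al. (2016) show that the minimax rate is $n^{-1/3}$, and Bibinger (2024) gives limit theory for spot volatility. Neither provides an efficiency bound. To our knowledge, the bound has not been determined for any non-Gaussian noise density. The obstacle is that the likelihood is an $n$-dimensional integral over the latent price, which spectral methods diagonalize only in the Gaussian case.

We solve this problem using the local indirect inference (L-II) principle of Frazier and Koo (2019), who extend Gouriéroux et al. (1993) to locally stationary models. They freeze a time-varying parameter, simulate the frozen model, and match auxiliary statistics from the simulation to those computed locally from the data.

To see how this applies to (1), take exponential noise. Over a period of length $n^{-2/3}$, volatility is nearly constant and the price moves by about $n^{-1/3}$. The lowest quotes in the period are just able to detect such a move. Their joint law is intractable but easy to simulate, so any function of them can serve as an auxiliary statistic. Bibinger et al. (2016) invert the mean of one such function. We show that statistics on short blocks can recover all the information in the sample. The resulting optimal variances for integrated volatility are as follows.

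| Noise | Optimal variance |
|---|---|
| Finite Fisher information $I$ | $8(nI)^{-1/2}\int\sigma_t^3dt$ |
| One-sided, density $\lambda$ at the boundary | $\kappa^{-1}(n\lambda)^{-2/3}\int\sigma_t^{10/3}dt$, with $\kappa$ universal |
| Gamma with shape $\alpha<2$ | of order $n^{-2/(2+\alpha)}$ |
| Gamma with shape $2$ | of order $(n\log n)^{-1/2}$ |

Several other ingredients have precedents. We use a score as the auxiliary statistic, as do Gallant and Tauchen (1996). We remove curvature bias with a product of independent averages, as in Robins et al. (2008). The main step draws two price paths from the posterior, a device from statistical physics (Nishimori, 2001), and exchanges them where they meet, as in Karlin and McGregor (1959).

Section 2 presents the model and the estimator, and Section 3 the asymptotic results. Sections 4 and 5 treat regular and one-sided noise, and Section 6 concludes. Appendix A contains the proofs.

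We write $\|\cdot\|$ for the sup-norm of a path and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. The positive constants $c$ and $C$ do not depend on $n$ and may change between occurrences. To clip at $B$ means to project onto $[-B,B]$. We set $\Lambda=\log\log n$, and $\lesssim$ denotes an inequality up to a factor $C\Lambda^C$. All statements are for large $n$.

## 2 The model

### 2.1 Structural model

Let $W$ be a Brownian motion for a filtration $(\mathcal F_t)$ to which $X$ is adapted, and put $v_t=\sigma_t^2$ with $\sigma_t>0$. The parameter of interest is
$$\theta=\int_0^1g(v_t)\,dt.$$
The choice $g(v)=v$ gives integrated volatility. General $g$ gives the functionals that Jacod and Rosenbaum (2013) study in the absence of noise.

**Assumption 1.**

(i) $v_t$ lies in a known interval $\mathcal V=[v_-,v_+]\subset(0,\infty)$. On $\mathcal V$, the function $g$ is $C^3$ and $g'$ does not vanish.

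(ii) $\sigma_t=\sigma_0+A_t+\int_0^t\gamma_sdW_s+M_t$. Here $A$ is adapted and càdlàg with total variation at most $C_0$. The square-integrable martingale $M$ satisfies $\langle M,W\rangle=0$ and $\langle M\rangle_t-\langle M\rangle_s\le C_0(t-s)$.

(iii) The processes $\mu$ and $\gamma$ are progressively measurable and bounded by $C_0$. For some $c_0>0$, $E|\mu_t-\mu_s|^2+E|\gamma_t-\gamma_s|^2\le C_0|t-s|^{c_0}$.

**Assumption 2.** The $\varepsilon_i$ are i.i.d. with known density $f$ and are independent of $\mathcal F_1$. Define $H^2(t)=\int\{\sqrt{f(y-t)}-\sqrt{f(y)}\}^2dy$. For some $a\in(0,1]$,
$$H(st)\le Cs^aH(t)\qquad\text{for all }s,t\in(0,1].$$

**Remark 1.** Assumption 1 permits leverage and jumps in volatility. Assumption 2 holds whenever $H$ is comparable near zero to a regularly varying function of positive index. It requires no moments, and $f$ may have jumps, cusps or poles. □

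Choose integers $m$ such that
$$r=\sqrt{m/n}\to0\qquad\text{and}\qquad c\le mH^2(r)\le C. \tag{2}$$
Up to constants, $r$ solves $nr^2H^2(r)=1$. Thus the price moves by about $r$ over $m$ observations, and $m$ observations can just detect a shift of that size.

The *frozen model* has constant volatility and no drift:
$$Y_i=r\sqrt v\,w(i/m)+\varepsilon_i, \tag{3}$$
where $w$ is a standard Brownian motion. We write $E_v$ for expectation in (3), and $J_n(v)$ for the Fisher information about $v$ in $Y_1,\dots,Y_n$. The efficiency bound will be
$$\Sigma_n=\int_0^1\frac{g'(v_t)^2}{J_n(v_t)}\,dt .$$
Expectations in (3) can be simulated to any accuracy, and we treat them as exact.

### 2.2 Auxiliary statistics

A *cell* consists of $m$ consecutive observations, and a *block* of $L$ consecutive cells. For a path $x$ on $[0,L]$, let $P_x$ be the law of $(rx(i/m)+\varepsilon_i)_{i\le Lm}$. For a bounded block statistic $\phi$, put $\Psi_\phi(x)=\int\phi\,dP_x$. The binding function of $\phi$ is $v\mapsto E_v\phi=E\Psi_\phi(\sqrt v\,w)$.

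We call $\phi$ *invariant* if it depends only on the differences $Y_i-Y_1$. Its smoothed version is $\phi^\eta(y)=E\phi(y+\eta rZ)$, where $Z$ is a standard normal vector. The first statistic provides a preliminary estimate.

**Lemma 1.** *There are a fixed $L_0$ and an invariant statistic $\phi^\circ$ on $L_0$ cells such that $|\phi^\circ|\le1$, $\Psi_{\phi^\circ}$ is $C$-Lipschitz, and $b(v)=E_v\phi^\circ$ satisfies $b'\le-c$ on $\mathcal V$.*

The second statistic approximates the score. Let $\Pi_0$ partition $[0,L]$ into unit intervals. Obtain $\Pi_j$ from $\Pi_{j-1}$ by splitting, at a middle point of the grid $m^{-1}\mathbb Z$, every interval with at least two grid steps. Put
$$S_Q=\frac12\sum_{[s,t]\in\Pi_Q}\Big\{\frac{(w(t)-w(s))^2}{t-s}-1\Big\}.$$

For $u\in\mathcal V$, clip $S_Q$ at $B$ and let $\phi_u$ be its conditional mean, under $E_u$, given the differences. Let $\bar\phi_u$ be the average of $\phi_u^\eta$ on the block and on the block in reverse order. With $b_u(v)=E_v\bar\phi_u$, set
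$$\psi_u=\{\bar\phi_u-b_u(u)\}/b_u'(u).$$

A *window* consists of $2p$ blocks. It has $T=2pL$ cells and covers a period of length $\Delta=Tr^2$. Let $\psi_{u,1}$ and $\psi_{u,2}$ be the averages of $\psi_u$ over its two halves, and define
$$G_u=g(u)+g'(u)\frac{\psi_{u,1}+\psi_{u,2}}2+\frac12\Big\{g''(u)-g'(u)\frac{b_u''(u)}{b_u'(u)}\Big\}\psi_{u,1}\psi_{u,2}. \tag{4}$$
This inverts the binding function to second order around $u$. Write $\Psi_u=\Psi_{G_u}$.

**Lemma 2.** *The constants $L\ge L_0,Q,B,\eta,p$ can be chosen, depending only on $n,m,f,g$ and $\mathcal V$, so that the following hold uniformly in $u,v\in\mathcal V$.*

(a) *$G_u$ is invariant, and is unchanged when the window is reversed.*

(b) *$T$, $|G_u|$ and the first two derivatives of $\Psi_u$ with respect to the sup-norm are bounded by $\Lambda$.*

(c) *$|E_vG_u-g(v)|\le\Lambda|v-u|^3$.*

(d) *$\Delta J_n(u)\operatorname{Var}_u(G_u)/g'(u)^2\to1$.*

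### 2.3 Estimation of the volatility functional

Leverage can shift the mean of $G_u$ by a term of order $r$, which is the order of the standard error. Its coefficient is also obtained by simulation:
$$\beta(u)=\frac{\partial}{\partial z}E\Psi_u\Big(s\mapsto\sqrt u\,w(s)+\frac z2\{w(s)^2-s\}\Big)\Big|_{z=0}.$$

**Algorithm 1 (L-II for volatility).**

1. Divide the sample into complete windows, starting at the times $t_k=k\Delta$. Let $\phi_k^\circ$ be $\phi^\circ$ evaluated on the first $L_0$ cells of window $k$.

2. Put $K=\lceil r^{-3/4}\rceil$. Set $\hat v_k=v_-$ for $k<K$. For $k\ge K$, match the observed and simulated statistics:
$$\hat v_k=\arg\min_{v\in\mathcal V}\Big|K^{-1}\sum_{j=k-K}^{k-1}\phi_j^\circ-b(v)\Big|.$$

3. Put $\rho=1/\lceil\log n\rceil$ and $s_j=j\rho^2$. Fix a point $y_0$ at which the noise distribution function $F$ has a positive derivative. Let $\hat X_j$ be the $F(y_0)$-quantile of the $\lceil\sqrt n\rceil$ observations nearest to $s_j$. Let $\hat\sigma_j=\sqrt{\hat v_k}$ for the last $t_k\le s_j$.

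4. Divide $[0,1]$ into intervals $\mathcal I$ of length $\rho$ and compute
$$\hat c_{\mathcal I}=\rho^{-1}\sum_{(s_{j-1},s_j)\subset\mathcal I}(\hat X_j-\hat X_{j-1})(\hat\sigma_j-\hat\sigma_{j-1}).$$
For $t_k\in\mathcal I$, let $\hat\gamma_k$ be $\hat c_{\mathcal I}/\sqrt{\hat v_k}$ clipped at $\Lambda$.

5. Let $G_k$ be $G_{\hat v_k}$ evaluated on window $k$. Report
$$\hat\theta=\Delta\sum_k\{G_k-r\beta(\hat v_k)\hat\gamma_k\},\qquad\hat\Sigma_n=\Delta^2\sum_k\operatorname{Var}_u(G_u)\big|_{u=\hat v_k}.$$

## 3 Asymptotic behavior of L-II

### 3.1 Information in the frozen model

For a block from (3), let $\mathcal Y^-$ be generated by the differences $Y_i-Y_1$. Let $\mathcal Y^+$ be generated by the observations and the terminal price. Thus $\mathcal Y^+$ reveals the price at both ends of the block, while $\mathcal Y^-$ reveals it at neither. Denote the corresponding Fisher informations by $J_L^-(v)$ and $J_L^+(v)$.

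**Theorem 1.** *Under Assumption 2, for any $m$ satisfying (2):*

(i) *$c\le r^2J_n(v)\le C$ on $\mathcal V$;*

(ii) *$\lim_{L\to\infty}\limsup_n\sup_v|r^2J_n(v)-J_L^\pm(v)/L|=0$;*

(iii) *$\lim_{\delta\to0}\limsup_n\sup_{|u-v|\le\delta}r^2|J_n(u)-J_n(v)|=0$.*

**Remark 2.** Part (ii) is what makes a local method efficient. The estimator uses the information $J_L^-$, the lower bound concedes $J_L^+$, and the two agree to first order. □

### 3.2 Asymptotic distribution

**Theorem 2.** *Under Assumptions 1 and 2, $\hat\Sigma_n/\Sigma_n\to_p1$ and, stably with respect to $\mathcal F_1$,*
$$\Sigma_n^{-1/2}(\hat\theta-\theta)\to_d\mathcal N(0,1).$$

**Remark 3.** It matters that the binding functions are simulated at the actual sample size. Under Assumption 2 they need not converge, and when they do, no rate is guaranteed. Replacing them by limits could therefore leave a bias larger than $r$. □

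### 3.3 Efficiency

Let $\mathcal C$ be the class of deterministic volatility paths that satisfy Assumption 1 with $X_0=\mu=\gamma=M=0$. Fix a continuous $v^\circ\in\mathcal C$ with values in the interior of $\mathcal V$, such that $\sqrt{v^\circ}$ has variation less than $C_0$. Define
$$\mathcal R_n(\delta)=\inf_{\tilde\theta}\ \sup_{v\in\mathcal C,\ \|v-v^\circ\|\le\delta}E(\tilde\theta-\theta)^2\big/\Sigma_n(v^\circ),$$
where the infimum is over all estimators.

**Theorem 3.** *Under Assumptions 1(i) and 2,*
$$\lim_{\delta\to0}\liminf_n\mathcal R_n(\delta)=\lim_{\delta\to0}\limsup_n\mathcal R_n(\delta)=1.$$
*Moreover, $E(\hat\theta-\theta)^2/\Sigma_n\to1$ uniformly over $\mathcal C$.*

## 4 Simple example: regular noise

Suppose that $f$ is absolutely continuous with $I=\int(f')^2/f<\infty$. Then $H^2(t)\sim It^2/4$, so $r$ is of order $n^{-1/4}$.

**Corollary 1.** *Uniformly on $\mathcal V$, $J_n(v)\sim\sqrt{nI}/(8v^{3/2})$. Hence*
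$$\Sigma_n\sim\frac8{\sqrt{nI}}\int_0^1g'(\sigma_t^2)^2\sigma_t^3\,dt .$$

The Gaussian benchmark has $\tau$ in place of $I^{-1/2}$. Since $I^{-1/2}\le\tau$, with equality only for Gaussian noise, L-II improves on the benchmark for every other regular density. For Laplace or Student $t_3$ noise, the variance is divided by $\sqrt2$. Cauchy noise, for which the benchmark is infinite, has $I=1/2$.

## 5 Limit order book model

Suppose now that $f$ vanishes on $(-\infty,0)$ and that $f(0+)=\lambda>0$. Assume that $\sqrt f$ is absolutely continuous on $(0,\infty)$ with a square-integrable derivative. Exponential noise is the leading case. Here $H^2(t)\sim\lambda|t|$.

**Corollary 2.** *There is a universal constant $\kappa\in(0,\infty)$ such that $J_n(v)\sim\kappa(n\lambda)^{2/3}v^{-5/3}$ uniformly on $\mathcal V$. Hence*
$$\Sigma_n\sim\frac1{\kappa(n\lambda)^{2/3}}\int_0^1g'(\sigma_t^2)^2\sigma_t^{10/3}\,dt .$$

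Together with Theorems 2 and 3, this supplements the rate of Bibinger et al. (2016) with the exact bound, an estimator attaining it, and confidence intervals.

Other behavior at the boundary changes the rate. Gamma noise with shape $\alpha<2$ has $H^2(t)\asymp|t|^\alpha$, and shape $2$ has $H^2(t)\asymp t^2\log(1/|t|)$ (Ibragimov and Has'minskii, 1981). By Theorems 1 and 3, the minimax rates are $n^{-1/(2+\alpha)}$ and $(n\log n)^{-1/4}$, respectively.

## 6 Discussion

We have obtained the efficiency bound for volatility functionals under a general noise density and shown that local indirect inference attains it. As in Reiß (2011), the lower bound concerns deterministic volatility paths. Under stochastic volatility, the estimator has the same variance formula, evaluated along the realized path.

The noise law is taken as known. This strengthens the lower bound, but it leaves open when the bound can be attained with $f$ unknown. We have also not treated price jumps or dependent noise, evaluated $\kappa$, or studied the choice of tuning constants in finite samples.

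## Appendix A Proofs of main results

Sections A.1–A.4 concern the frozen model, and their bounds are uniform in $v\in\mathcal V$.

### A.1 Preliminary lemmas

The function $H$ is even and subadditive, and it is bounded below outside each neighborhood of zero. Assumption 2 and (2) therefore give, for each fixed $R$,
$$mH^2(rt)\le C(|t|^{2a}+t^2)\ \ \text{for all }t,\qquad mH^2(rt)\ge c_R|t|^{2a}\ \ \text{for }1\le|t|\le R/r. \tag{A.1}$$
Squared Hellinger distance is subadditive over products, and Hellinger distance bounds total variation. Hence
$$\mathrm{TV}(P_x,P_{x'})\le C\sqrt L\,\|x-x'\|^a. \tag{A.2}$$
For the same reason, adding $\eta rZ$ with $\eta\le1$ changes $P_x$ by at most $C\sqrt L\,\eta^a$ in total variation.

We also use a continuity property. If $EU^4\le C$, then $\|E[U|V]\|_2$ is uniformly continuous in the law of $(U,V)$ for total variation. Indeed, clipping $U$ at $B$ changes it by at most $C/B$. When $|U|\le B$, its square equals $\sup_{|h|\le B}E[2Uh(V)-h(V)^2]$.

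**Lemma 3.** *Let $V$ have density $p_\xi$ given $\xi$, let $\xi'$ be an independent copy of $\xi$, and let $Eh(\xi)=0$. Then*
$$\|E[h(\xi)|V]\|_2^2\le4E\Big[h(\xi)^2\int(\sqrt{p_\xi}-\sqrt{p_{\xi'}})^2\Big].$$

*Proof.* We have $E[h(\xi)p_\xi]=E[h(\xi)(p_\xi-p_{\xi'})]$. By Cauchy–Schwarz, its square is at most $E[h(\xi)^2(\sqrt{p_\xi}-\sqrt{p_{\xi'}})^2]\cdot4Ep_\xi$. Divide by $Ep_\xi$ and integrate. ∎

**Lemma 4.** *If $|\phi|\le B$, the first three derivatives of $\Psi_{\phi^\eta}$ are bounded by $C_{L,\eta}B$.*

*Proof.* Let $\tilde f$ be the density of $\varepsilon_1+\eta rZ_1$, and put $\ell_j=r^j\tilde f^{(j)}/\tilde f$. Up to sign, $\ell_j$ is $\eta^{-j}$ times the conditional mean of the $j$th Hermite polynomial of $Z_1$, given $\varepsilon_1+\eta rZ_1$. By Lemma 3 and (A.1), $\ell_1,\ell_2,\ell_3$ have mean zero and variance at most $C_\eta/m$ under $\tilde f$.

Differentiate $\int\phi(y)\prod_i\tilde f(y_i-rx(i/m))\,dy$ up to three times in a direction of sup-norm one. The result is the expectation of $\phi$ times a bounded number of sums. Each sum runs over $d\le3$ distinct indices, and its terms are products of one $\ell_j$ per index, with bounded coefficients. Terms with different index sets are orthogonal. Each sum thus has second moment at most $C(Lm)^d(C_\eta/m)^d$. ∎

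**Lemma 5.** *For every $\epsilon>0$, there are a constant $D$ and a shift-equivariant cell statistic $\zeta$ that is within $Dr\sqrt v$ of the cell's initial price with probability at least $1-\epsilon$.*

*Proof.* We use the discretized likelihood argument of Le Cam (1986). Keep the first $m'=\lceil\delta m\rceil$ observations. By (A.1), replacing the price by its initial value costs $C\sqrt\delta$ in total variation. Given $\varepsilon_1$, the differences $Y_i-Y_1$, $i\ge2$, are then a location sample with parameter $-\varepsilon_1$.

Choose $R$ with $P(|\varepsilon_1|>R-1)\le\epsilon/3$. Outside this event, moving the parameter to the nearest point of $r\mathbb Z\cap[-R,R]$ costs another $C\sqrt\delta$. Fix $\delta$ so that the two costs total at most $\epsilon/3$.

Let $\hat\vartheta$ maximize the likelihood on this grid. Apply Markov's inequality to the square roots of the likelihood ratios. By (A.1), an error of more than $D'$ grid steps has probability at most $\sum_{|j|>D'}\exp(-c_R\delta|j|^{2a})$. This is below $\epsilon/3$ for large $D'$. Take $\zeta=Y_1+\hat\vartheta$. ∎

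Let $S$ denote $S_Q$ for the full grid. Then $S/v$ is the score of the latent prices, so
$$v^2J_L^\pm(v)=\|E[S|\mathcal Y^\pm]\|_2^2,\qquad v\,\partial_vE_v\phi=E_v[\phi S]\ \ \text{for bounded }\phi.$$

**Lemma 6.** *We have $\|E[S-S_Q|\mathcal Y^\pm]\|_2\le C\sqrt L\,2^{-aQ/2}$ and $J_L^+\le CL$.*

*Proof.* Use Lévy's construction of $w$ along the partitions $\Pi_j$. Each interval split at level $j\ge1$ has length at most $C2^{-j}$. It carries an independent standard normal coefficient $\xi$, which multiplies a tent function of height at most $C2^{-j/2}$ supported on that interval. Moreover, $S_j-S_{j-1}=\frac12\sum(\xi^2-1)$, summed over these intervals.

Condition on the observations and on the coefficients of all other levels, including the unit increments. This $\sigma$-field contains $\mathcal Y^+$. After the other levels are subtracted, the intervals form independent experiments, with at most $Lm$ observations in total. Lemma 3 and (A.1) give
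$$\|E[S_j-S_{j-1}|\mathcal Y^\pm]\|_2^2\le C\cdot Lm\cdot m^{-1}2^{-aj}.$$
Sum the square roots over $j>Q$. The second claim follows by taking $Q=0$, since $ES_0^2=L/2$. ∎

### A.2 Proof of Lemma 1

Add $\eta rZ$ to the data, and let $\zeta_k$ be the statistic of Lemma 5 on cell $k$. Let $\phi^\circ$ be the mean over $Z$ of $\cos\{(\zeta_{L_0}-\zeta_1)/(r\sqrt{L_0})\}$. Lemma 4 gives the Lipschitz bound.

The argument of the cosine is $\sqrt{v/L_0}\,\{w(L_0-1)-w(1)\}+U$. Here $U$ is independent of the first term. It is a randomized function, not depending on $v$, of the $\mathcal Y^+$-data of cells $1$ and $L_0$. Therefore
$$b(v)=e^{-v(L_0-2)/(2L_0)}E_v\cos U,\qquad|\partial_vE_v\cos U|\le(2J_1^+)^{1/2}\|1-\cos U\|_2 .$$
By Lemma 5, $\|1-\cos U\|_2$ is arbitrarily small if we take $\epsilon$ and $\eta$ small and then $L_0\ge4$ large. Since $J_1^+\le C$, we can arrange that $E_v\cos U\ge1/2$ and $|\partial_vE_v\cos U|\le1/16$. Then $b'\le-e^{-v_+/2}/16$. ∎

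### A.3 Proof of Theorem 1

**Part 1: Reduction to blocks.** Within-block differences from disjoint blocks are i.i.d. If we complete the last block and reveal the price at all block ends, the data become i.i.d. copies of the $\mathcal Y^+$-experiment. Hence
$$\lfloor n/(Lm)\rfloor J_L^-\le J_n\le\lceil n/(Lm)\rceil J_L^+ .$$
Since $n/m=r^{-2}$, claim (i) follows from Lemma 6 and $J_{L_0}^-\ge(b')^2$.

Next, $v^2(J_L^+-J_L^-)=\|E[S|\mathcal Y^+]-E[S|\mathcal Y^-]\|_2^2$. By Lemma 6, claim (ii) follows if, for each fixed $Q$,
$$\lim_{L\to\infty}\limsup_n\sup_vL^{-1/2}\,\|E[S_Q|\mathcal Y^+]-E[S_Q|\mathcal Y^-]\|_2=0. \tag{A.3}$$

**Part 2: Exchanging two posterior paths.** Put $z=w-Y_1/(r\sqrt v)$. Then $\mathcal Y^+$ is generated by $\mathcal Y^-$, $z(0)$ and $z(L)$. Let $\mathbb W$ be Wiener measure on $[0,L]$ with Lebesgue measure as initial distribution. By a change of variables, the law of $z$ given $\mathcal Y^-$ is proportional to
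$$\prod_if\big(Y_i-Y_1-r\sqrt v\,z(i/m)\big)\,\mathbb W(dz).$$
Draw $z'$ from this conditional law using independent randomness. Jointly with the differences, $z'$ has the same law as $z$.

Consider the map that exchanges $z$ and $z'$ between their first and last meeting times. It fixes the endpoints and the product of the two likelihoods. It also preserves $\mathbb W\otimes\mathbb W$. To see this, note that it fixes $z+z'$ and reflects $z-z'$ between its first and last zeros. That reflection is the composition of three maps: reflection after the first zero, reflection before the last zero, and a change of sign. Each preserves the measure, by the reflection principle and the reversibility of $\mathbb W$.

Write $S_Q=\sum_{k\le L}h_k$, where $h_k$ depends on the increments of $z$ in cell $k$. The $h_k$ are i.i.d. and centered, with $\|h_k\|_4\le C_Q$. Define $h_k'$ from $z'$ in the same way.

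For an integer $l<L/2$, let $\mathcal E$ be the event that the paths meet both in $[0,l]$ and in $[L-l,L]$. The exchange reverses the sign of $1_{\mathcal E}\sum_{l<k\le L-l}(h_k-h_k')$. This variable therefore has mean zero given $\mathcal Y^-$ and the four endpoints. It follows that
$$\begin{aligned}\sqrt2\,\|E[S_Q|\mathcal Y^+]-E[S_Q|\mathcal Y^-]\|_2&=\Big\|E\Big[\sum_k(h_k-h_k')\,\Big|\,\mathcal Y^-,\text{endpoints}\Big]\Big\|_2\\&\le C_Q\big\{\sqrt l+\sqrt L\,P(\mathcal E^c)^{1/4}\big\}.\end{aligned}$$
To obtain (A.3), it remains to make $P(\mathcal E^c)$ small by choosing $l$ large, uniformly in $L$, $v$ and large $n$.

**Part 3: The paths meet.** Fix $\epsilon>0$, and take $\zeta$ and $D$ from Lemma 5. For $1\le k<L$, put
$$U_k=z(k)-\frac{\zeta_{k+1}-Y_1}{r\sqrt v},$$
and define $U_k'$ from $z'$. By equivariance, $\zeta_{k+1}-Y_1$ is $\mathcal Y^-$-measurable, and the $U_k$ are i.i.d. with $P(|U_k|>D)\le\epsilon$. The sequence $(U_k')$ has the same law, and $U_k-U_k'=z(k)-z'(k)$.

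We first bound $\pi=P(|z(k)-z'(k)|\le\delta)$. It equals $P(|w(k)-\hat w|\le\delta)$, where $\hat w=z'(k)+Y_1/(r\sqrt v)$ is a randomized function of $Y$. Let $e$ be the tent function of height one on $[k-1,k+1]$. By (A.2) and the Cameron–Martin theorem, the laws of $(w+te,Y)$ and $(w,Y)$ differ by at most $Ct^a$ for $0\le t\le1$. The constant does not depend on $L$, since only two cells are affected.

The events $\{|w(k)+t-\hat w|\le\delta\}$, for $t=0,3\delta,\dots,3(q-1)\delta$, are disjoint. Hence $\pi\le1/q+C(q\delta)^a$. Choose $q$ and then $\delta$ so that $\pi\le\epsilon$.

Call $k$ good if $|U_k|,|U_k'|\le D$ and $|U_k-U_k'|>\delta$. By Markov's inequality, at least half of $1,\dots,l$ are good with probability at least $1-6\epsilon$. Let $\bar U_k$ and $\bar U_k'$ be the variables clipped at $D$.

If the continuous paths do not meet in $[0,l]$, then all the $U_k-U_k'$ with $k\le l$ have the same sign. When half the indices are good, this forces $|\sum_{k\le l}(\bar U_k-\bar U_k')|\ge\delta l/2$. However, the two sums have equal means, and each has variance at most $D^2l$. By Chebyshev's inequality,
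$$P(\text{no meeting in }[0,l])\le6\epsilon+16D^2/(\delta^2l).$$
The indices $L-l,\dots,L-1$ give the same bound at the other end. This proves (ii).

**Part 4: Equicontinuity.** Fix $L$ and $Q$. By (A.2), the law of $(w,Y)$ is continuous in $v$ for total variation, uniformly in $n$. The continuity property of Section A.1 then makes $\|E[S_Q|\mathcal Y^-]\|_2$ equicontinuous in $v$. Lemma 6 and (ii) give (iii). ∎

### A.4 Proof of Lemma 2

Fix a small $\epsilon>0$. By Theorem 1, choose $L\ge L_0$ so that $J_L^-/(Lr^2J_n)$ is within $\epsilon$ of one.

Let $\bar S$ be $S_Q$ clipped at $B$. By Lemma 6, $\phi_u=E_u[\bar S|\mathcal Y^-]$ is arbitrarily close in $L^2$ to $E_u[S|\mathcal Y^-]$ once $Q$ and then $B$ are large. The bound following (A.2) gives
$$E_u(\phi_u^\eta)^2\le E_u\phi_u^2+C_LB^2\eta^a,\qquad|E_u[\phi_u^\eta\bar S]-E_u\phi_u^2|\le C_LB^2\eta^a .$$

In the frozen model, the differences of a reversed block have the same law as those of the original block. Averaging over reversal therefore leaves the binding function unchanged and does not increase the variance. In particular, $ub_u'(u)=E_u[\phi_u^\eta S]$.

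For small $\eta$, it follows that $ub_u'(u)$ is arbitrarily close to $u^2J_L^-(u)$. The variance of $\bar\phi_u$ exceeds this number by an arbitrarily small amount at most. Together with the Cramér–Rao inequality, this lets us arrange that
$$1\le J_L^-(u)\operatorname{Var}_u(\psi_u)\le1+\epsilon .$$

By Lemma 4, $b_u$ has three bounded derivatives. The two halves of a window are independent, and each has mean $\{b_u(v)-b_u(u)\}/b_u'(u)$. A Taylor expansion in (4) gives $|E_vG_u-g(v)|\le C_\epsilon|v-u|^3$. Also,
$$\operatorname{Var}_u(G_u)=g'(u)^2\operatorname{Var}_u(\psi_u)/(2p)+O_\epsilon(p^{-2}).$$
For large $p$, the ratio in (d) is thus within $C\epsilon$ of one.

Property (a) holds by construction. Since the noise is independent across blocks, $\Psi_u$ is a polynomial in the block functions $\Psi_{\bar\phi_u}$, so Lemma 4 bounds its derivatives. We have obtained (b) and (c) with a constant $C_\epsilon$, for all $n\ge n_\epsilon$. Finally, let $\epsilon\to0$ so slowly that $n\ge n_\epsilon$ and $C_\epsilon\le\Lambda$. ∎

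### A.5 Proof of Theorem 2

Let $\mathcal G_k$ be generated by $\mathcal F_{t_k}$ and the noise up to time $t_k$, and write $E_k=E[\,\cdot\,|\mathcal G_k]$. Let $\nu_k$ be the variation of $A$ on window $k$, so that $\sum_k\nu_k\le C_0$. Put $N=\int\gamma\,dW+M$.

**Part 1: Freezing.** For $s\in[0,T]$, define
$$x_k(s)=\frac{X_{t_k+r^2s}-X_{t_k}}r,\qquad w_k(s)=\frac{W_{t_k+r^2s}-W_{t_k}}r,\qquad e_k=x_k-\sigma_{t_k}w_k .$$
Then
$$e_k(s)=r\mu_{t_k}s+\frac r2\gamma_{t_k}\{w_k(s)^2-s\}+\int_0^s(M_{t_k+r^2u}-M_{t_k})\,dw_k(u)+\tilde e_k(s). \tag{A.4}$$
The remainder $\tilde e_k$ collects the increments of $\mu$, $\gamma$ and $A$. Assumption 1 and the Burkholder–Davis–Gundy inequality give
$$E\|\tilde e_k\|\lesssim r^{1+c}+E\nu_k,\qquad E\|e_k\|^j\lesssim r^j+E\nu_k\quad(j=1,2). \tag{A.5}$$

**Part 2: The preliminary estimate.** For $k\ge K$, Lemma 1 gives
$$|\hat v_k-v_{t_k}|\le\frac CK\Big|\sum_j(\phi_j^\circ-E_j\phi_j^\circ)\Big|+C\min\Big\{1,\frac1K\sum_j\big(E_j\|e_j\|+|v_{t_j}-v_{t_k}|\big)\Big\}, \tag{A.6}$$
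with sums over $k-K\le j<k$. The first term is an average of bounded martingale differences, so its $L^6$ norm is $O(K^{-1/2})$. Bound the cube of the minimum by its square. The first $K$ windows contribute $O(K\Delta)$, and therefore
$$\Delta\sum_kE|\hat v_k-v_{t_k}|^3\lesssim K^{-3/2}+K\Delta\lesssim r^{9/8}. \tag{A.7}$$

**Part 3: The leverage estimate.** Write $\delta_j$ for the increment over $[s_{j-1},s_j]$. Hoeffding's inequality and the exponential martingale inequality show that, outside an event of probability $O(n^{-c})$,
$$\max_j|\hat X_j-X_{s_j}-y_0|\le n^{-1/8},\qquad\max_j|\delta_jX|\le\rho^{1/2}.$$
The periods used by different $\hat\sigma_j$ are disjoint. Taking expectations in (A.6) therefore gives
$$\sum_jE|\hat\sigma_j-\sigma_{s_j}|\lesssim\rho^{-2}r^{3/8}+1\lesssim1.$$
Outside the exceptional event, we may thus replace $\hat c_{\mathcal I}$ by $\rho^{-1}\sum\delta_jX\,\delta_jN$. Averaged over $\mathcal I$, the $L^1$ cost is $\lesssim\rho^{1/2}$.

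Up to a drift term of $L^1$ norm $O(\rho^3)$, the variable $\delta_jX\,\delta_jN-\int_{s_{j-1}}^{s_j}\sigma_t\gamma_tdt$ is a martingale difference with $L^{3/2}$ norm $O(\rho^2)$. By Burkholder's inequality, a sum of $1/\rho$ such differences has $L^{3/2}$ norm $O(\rho^{4/3})$. Hence $\hat c_{\mathcal I}$ estimates the average of $\sigma\gamma$ over $\mathcal I$ with mean error $\lesssim\rho^{1/3}$. Assumption 1, (A.7) and the clipping now yield
$$\Delta\sum_kE|\hat\gamma_k-\gamma_{t_k}|\lesssim\rho^c. \tag{A.8}$$

**Part 4: Bias.** By invariance, $E_kG_k=E_k\Psi_{\hat v_k}(x_k)$. Expand $\Psi_{\hat v_k}$ to first order around $\sigma_{t_k}w_k$. The error is at most $\Lambda\|e_k\|^2$, and the first three terms of (A.4) contribute as follows.

*Drift.* Reversing a window preserves $G_u$ and changes the sign of a linear trend. The map $z\mapsto E\Psi_u(s\mapsto\sqrt v\,w(s)+zs)$ is therefore even, and its derivative at zero vanishes. So the drift contributes nothing. By Gaussian integration by parts, the same fact reads
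$$E[\Psi_u(\sqrt v\,w)\,w(T)]=0. \tag{A.9}$$

*Leverage.* This term contributes $r\gamma_{t_k}\beta(\hat v_k)$, up to an error $\lesssim r|\hat v_k-v_{t_k}|$.

*Orthogonal martingale.* Martingale representation and $\langle M,W\rangle=0$ imply that increments of $M$ after $t_k$ have mean zero given $\mathcal G_k$ and $w_k$. Approximation by Riemann sums shows the same for the integral in (A.4). So this term contributes nothing.

Lemma 2(c), (A.5) and (A.7) now give
$$E_kG_k=g(v_{t_k})+r\gamma_{t_k}\beta(\hat v_k)+R_k,\qquad\Delta\sum_kE|R_k|\lesssim r^{1+c}.$$

On window $k$, the difference $g(v_t)-g(v_{t_k})$ is a bounded $\mathcal G_k$-measurable multiple of $N_t-N_{t_k}$, plus $O(\nu_k+|N_t-N_{t_k}|^2)$. The martingale terms are orthogonal across windows. Hence $\Delta\sum_kg(v_{t_k})-\theta$ is $O(\Delta)$ in $L^1$. Combining this with (A.8),
$$\frac{\hat\theta-\theta}r=\sum_k\xi_k+o_{L^1}(1),\qquad\xi_k=\frac\Delta r(G_k-E_kG_k),\qquad|\xi_k|\lesssim r. \tag{A.10}$$

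**Part 5: Variance.** Let $V_n=\sum_kE_k\xi_k^2$. By (A.2), the conditional variance of $G_k$ differs from $\operatorname{Var}_u(G_u)$ at $u=\hat v_k$ by an amount $\lesssim E_k\|x_k-\sqrt{\hat v_k}\,w_k\|^a$. Thus (A.5) and (A.7) give $V_n-r^{-2}\hat\Sigma_n\to0$ in $L^1$.

Lemma 2(d), Theorem 1(i) and (iii), and (A.7) give $r^{-2}(\hat\Sigma_n-\Sigma_n)\to0$ in $L^1$. Since $c\le r^{-2}\Sigma_n\le C$, it follows that $\hat\Sigma_n/\Sigma_n\to_p1$.

**Part 6: Stable convergence.** The argument follows Jacod (1997). By Theorem 1, every subsequence has a further subsequence along which $r^2J_n$ converges uniformly. Along it, $V_n$ and $r^{-2}\Sigma_n$ converge in probability to an $\mathcal F_1$-measurable variable $V\in[c,C]$. Stop the array before its predictable variation exceeds $C+1$. This changes it with probability tending to zero.

Let $U$ be bounded and $\mathcal F_1$-measurable, and put $d_k=E[U|\mathcal F_{t_{k+1}}]-E[U|\mathcal F_{t_k}]$. We claim that
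$$\sum_kE|E_k[\xi_kd_k]|\to0. \tag{A.11}$$
The sum is at most $C\|U\|_2$ for every square-integrable $U$. By the Kunita–Watanabe decomposition, it therefore suffices to treat martingales orthogonal to $W$ and integrals of bounded simple processes against $W$.

Before stopping, $E_k[\xi_kd_k]=(\Delta/r)E_k[\Psi_{\hat v_k}(x_k)d_k]$. Replacing $x_k$ by $\sigma_{t_k}w_k$ has total cost $\lesssim r(\sum_kE\|e_k\|^2)^{1/2}\lesssim r$. After this replacement, orthogonal martingales contribute zero by martingale representation. Simple integrals contribute zero by (A.9), except in the finitely many windows where the integrand changes. Each of those contributes $\lesssim r$. This proves (A.11).

For $t\in\mathbb R$, the products $\prod_{j\le k}e^{it\xi_j}/E_je^{it\xi_j}$ form a bounded martingale with mean one. The covariance of its terminal value with $U$ is bounded in modulus by
$$C\sum_k\big\{E|E_k[\xi_kd_k]|+E[\xi_k^2|d_k|]\big\},$$
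which tends to zero by (A.10) and (A.11). Moreover, $\prod_kE_ke^{it\xi_k}\to_pe^{-t^2V/2}$. Hence
$$E\big[Ue^{it\sum_k\xi_k+t^2V/2}\big]\to EU.$$
Replacing $U$ by $Ue^{-t^2V/2}$ shows that $\sum_k\xi_k$ converges stably to a centered mixed normal variable with variance $V$. The theorem follows from (A.10). ∎

### A.6 Proof of Theorem 3

**Part 1: Upper bound.** The estimates in Parts 1–5 of Section A.5 are uniform over $\mathcal C$. In this class the $\nu_k$ and the second term of (A.6) are deterministic, and (A.5) holds conditionally on $\mathcal G_k$. The $L^6$ bound for the first term of (A.6) then gives $\|\Delta\sum_kR_k\|_2=o(r)$.

The Riemann error is deterministic. The leverage term is $o(r)$ in $L^2$ by (A.8) and the clipping. So (A.10) holds in $L^2$, and
$$E(\hat\theta-\theta)^2=r^2\{EV_n+o(1)\}=\Sigma_n\{1+o(1)\}$$
uniformly over $\mathcal C$. Theorem 1(iii) gives the upper bound on $\mathcal R_n(\delta)$.

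**Part 2: Lower bound.** Fix $\delta$ and $L$. Choose $q$ so that $v^\circ$ oscillates by at most $\delta/2$ on intervals of length $2/q$. Consider step functions whose interior knots are the block ends nearest to $j/q$, and whose levels satisfy $|\vartheta_j-v^\circ(j/q)|\le\delta'$. For small $\delta'$, they belong to $\mathcal C$ and lie within $\delta$ of $v^\circ$.

Give the levels independent smooth priors that vanish at the ends of their ranges and have Fisher information $I_0<\infty$. Write $\bar E$ for the prior mean. Complete the last block and reveal the price at all block ends, which can only reduce the risk. The information matrix is then diagonal, with entries $n_jJ_L^+(\vartheta_j)$, where $n_j\sim1/(qLr^2)$.

By the multivariate van Trees inequality (Gill and Levit, 1995), every estimator has Bayes risk at least
$$\sum_{j=1}^q\frac{(\bar E\,\partial\theta/\partial\vartheta_j)^2}{n_j\bar EJ_L^+(\vartheta_j)+I_0}=\{1+o(1)\}\,\frac{r^2}q\sum_{j=1}^q\frac{\{\bar Eg'(\vartheta_j)\}^2}{\bar EJ_L^+(\vartheta_j)/L}.$$
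Let $n\to\infty$, then $L\to\infty$, and then $\delta\to0$. By Theorem 1, the ratio of the right-hand side to $\Sigma_n(v^\circ)$ tends to one. ∎

### A.7 Proof of Corollaries 1 and 2

Fix $v$ and put $t=r\sqrt v$. For positive weights $\pi_1,\dots,\pi_d$ summing to one, consider
$$\mathcal D_t(z)=1-\int\prod_jf(y-tz_j)^{\pi_j}dy,\qquad\bar z=\sum_j\pi_jz_j .$$
The expansions below are uniform for bounded $z$.

In the regular case, differentiability in quadratic mean gives
$$\mathcal D_t(z)=\tfrac12It^2\sum_j\pi_j(z_j-\bar z)^2+o(t^2).$$

In the one-sided case, write $\mathcal D_t$ as the integral of the arithmetic mean minus the geometric mean of the translates $f_j=f(\cdot-tz_j)$. To the left of $t\max_jz_j$, the geometric mean vanishes. To the right, the difference is at most $C\sum_{j,l}(\sqrt{f_j}-\sqrt{f_l})^2$, whose integral there is $O(t^2)$. Thus
$$\mathcal D_t(z)=\lambda t\,(\max_jz_j-\bar z)+o(t).$$

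Choose $m\sim\{n/(vI)\}^{1/2}$ in the first case and $m\sim\{n/(v\lambda^2)\}^{1/3}$ in the second. Both choices satisfy (2), and they give $mIt^2\to1$ and $m\lambda t\to1$, respectively. For continuous paths $x_1,\dots,x_d$, the Hellinger transform of $(P_{\sqrt v\,x_j})_{j\le d}$ is
$$\prod_{i\le Lm}\{1-\mathcal D_t(x_1(i/m),\dots,x_d(i/m))\}.$$
In each case it converges to a limit that depends on neither $f$ nor $v$.

Convergence of Hellinger transforms is equivalent to weak convergence of experiments (Le Cam, 1986). That is, $\int\Phi(p_1,\dots,p_d)$ converges for every continuous function $\Phi$ of the densities that is homogeneous of degree one, and the limit is determined by the limiting transforms.

Now fix $L$ and $Q$. As $n\to\infty$, $S_Q$ converges in $L^2$ to its analogue on the dyadic partition. Generate the observations from a finitely valued approximation of $w$ in place of $w$. By (A.2) and the continuity property, this changes $\|E[S_Q|\mathcal Y^+]\|_2^2$ arbitrarily little, uniformly in $n$. Conditionally on $w(L)$, the modified quantity has the form
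$$\int\Big(\sum_j\omega_js_jp_j\Big)^2\Big/\sum_j\omega_jp_j,$$
where $\omega_j$ is the conditional probability of the $j$th path and $s_j$ is the corresponding conditional mean of the dyadic $S_Q$. This integral converges, and it is dominated by the conditional second moment of that variable.

By Lemma 6, $v^2J_L^+(v)$ therefore has a limit that depends only on $L$ and on which of the two cases holds. By Theorem 1, $v^2r^2J_n(v)$ converges to a positive finite constant that depends only on the case.

For one-sided noise, call this constant $\kappa$. Since $r^{-2}\sim(n\lambda)^{2/3}v^{1/3}$, Corollary 2 follows.

For regular noise, $r^{-2}\sim(nvI)^{1/2}$, and we may evaluate the constant using $\mathcal N(0,\tau^2)$ noise. Diagonalizing the covariance matrix gives
$$J_n(v)=\frac12\sum_{k=1}^n\Big\{v+4n\tau^2\sin^2\frac{(2k-1)\pi}{4n+2}\Big\}^{-2}\sim\frac{\sqrt n}{8\tau v^{3/2}} .$$
The constant is therefore $1/8$, which proves Corollary 1. In both cases, uniformity in $v$ follows from Theorem 1(iii). ∎
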